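\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\proof}{\noindent{\bf Proof}. }
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Quenched Large Deviations\\ and an Erd\H{o}s--R\'enyi Law\\ for the Random Lorentz Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A point particle moves in the plane among randomly placed convex scatterers of fixed density. The configuration is stationary and ergodic, with bounded geometry and finite horizon. We prove that, in almost every configuration, the mean velocity obeys a large deviation principle in a neighborhood of the origin. The rate function is deterministic, convex and even, and it vanishes only at zero. There is no small parameter, and neither independence nor recurrence is assumed. The main step shows that in every such configuration any unstable curve can be joined to any nearby stable curve in bounded time. We deduce the existence of the quenched free energy near zero, and a limit shape of Erd\H{o}s--R\'enyi type for a cloud of exponentially many particles.
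\end{abstract}

\section{Introduction and results}

By Cram\'er's theorem, the mean of $n$ bounded i.i.d.\ variables falls near $v$ with probability about $e^{-nI(v)}$. Erd\H{o}s and R\'enyi \cite{er} showed that $I$ can be read off from data: among $e^{\gamma n}$ windows of length $n$, the means that occur are those with $I(v)\le\gamma$. Chazottes and Collet \cite{cc} proved a sharp form of this law for piecewise expanding interval maps and for $v$ near the mean. Such a law presupposes a rate function, which they obtained from the spectral gap of a transfer operator. Young towers later gave rate functions near the mean for many hyperbolic systems, including the \emph{periodic} Lorentz gas \cite{ry,mn}, and Erd\H{o}s--R\'enyi laws followed \cite{dn,hn}.

We treat the Lorentz gas in a \emph{disordered} medium. It has no quotient by a lattice, and no spectral gap or Young tower is available. Its fluctuations have mainly been studied at vanishing density \cite{bbs,lt}, or for local perturbations of a periodic table \cite{dsv}. At fixed density, Lenci \cite{l1,l2} established the hyperbolic structure and showed that recurrence implies ergodicity; it also implies K-mixing \cite{cl}. Aimino and Liverani \cite{al} discuss the law of large numbers and develop a theory for simplified models, and Demers and Liverani \cite{dl} study a gas whose passage between cells is slowed down by gates. See \cite{dls} for a recent survey. We know of no earlier large deviation principle for a random Lorentz gas at fixed density.

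Fix $K>1$. A \emph{table} $\omega$ is a family of compact convex subsets of $\R^2$, the scatterers, with the following properties.
\begin{itemize}
\item[(T1)] Each boundary is $C^3$. Its curvature lies in $[1/K,K]$, and the derivative of the curvature is bounded by $K$ and is $K$-Lipschitz.
\item[(T2)] Distinct scatterers are at distance at least $1/K$.
\item[(T3)] Every segment of length $K$ enters some scatterer to depth at least $1/K$.
\end{itemize}
Tables form a compact space for local convergence. A \emph{random Lorentz gas} is a probability $\PP$ on this space which is invariant and ergodic under the translations of $\Z^2$ or of $\R^2$. Other lattices are covered after a uniform random shift. For example, the scatterers of a periodic table may be independently displaced, deformed or removed, to any extent compatible with (T1)--(T3).

The particle has unit speed and is reflected elastically. Its position at time $t$ is $q(t)$. An \emph{initial law} is a probability $\nu$ on positions and velocities with a continuous, compactly supported density. Our main result is the following.

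\begin{theorem}\label{t1}
There are $v_0,\kappa,C>0$, depending only on $K$, such that the following holds. For every random Lorentz gas there is a continuous, convex and even function $I$ on $\{|v|\le v_0\}$, with $I(0)=0$ and
$$0<I(v)\le C|v|^{1+\kappa}\qquad(v\ne0),$$
such that, for $\PP$-almost every table, every initial law $\nu$ and every nonempty open set $U\subset\{|v|<v_0\}$,
$$\lim_{t\to\infty}\frac1t\log\nu\Big(\frac{q(t)}t\in U\Big)=-\inf_U I .$$
\end{theorem}

The positivity of $I$ comes from an estimate that involves no randomness.

\begin{theorem}\label{t2}
For each $\eps>0$ there is $c(\eps)>0$, depending only on $\eps$ and $K$, such that in every table and for every initial law
$$\nu\big(|q(t)|\ge\eps t\big)=O(e^{-c(\eps)t}).$$
\end{theorem}

As in \cite{er,cc}, the rate function can be recovered from the extremes of a large sample.

\begin{theorem}\label{t3}
Let $\gamma_0=c(v_0/2)$. For $\PP$-almost every table and every initial law $\nu$ the following statements hold.
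\begin{itemize}
\item[(i)] If $\lambda\in\R^2$ and $|\lambda|<\gamma_0$, then
$$\lim_{t\to\infty}\frac1t\log\int e^{\lambda\cdot q(t)}d\nu=\max_{|v|\le v_0}\big(\lambda\cdot v-I(v)\big).$$
\item[(ii)] Let $q^1,q^2,\dots$ be trajectories in this table with independent initial conditions of law $\nu$, and let $0<\gamma<\gamma_0$. Almost surely, as the integer $n$ tends to infinity,
$$\{q^i(n)/n:\ 1\le i\le e^{\gamma n}\}\longrightarrow\{v:\ I(v)\le\gamma\}$$
in the Hausdorff distance.
\end{itemize}
\end{theorem}

\noindent{\bf Remarks}.

\noindent 1. Theorem \ref{t1} is local in $v$, as are the results of \cite{cc,ry,mn}. We do not prove it for all velocities. Nor do we prove that $I$ is quadratic at the origin, or a central limit theorem. Poisson configurations are excluded by (T2) and (T3).

\noindent 2. For random walks in a random environment, quenched large deviations follow from subadditivity \cite{ze,va}. That argument uses the Markov property and ellipticity. Most of our work consists in finding substitutes for these two properties, namely Lemma \ref{transfer} and Proposition \ref{connect}.

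\noindent 3. We borrow three further ideas. The splitting of a small planar set in Section 3 is due to Alberti, Cs\"ornyei and Preiss \cite{acp}. The entropy argument in Section 5 is modelled on \cite{bdky}. Cutting an orbit into a good core and two bad ends, in Section 6, is in the spirit of \cite{ct}.

\bigskip

Section 2 collects facts about dispersing billiards. In Section 3 we show that events of subexponential probability do not disturb local equilibrium, and we prove Theorem \ref{t2}. Section 4 uses this to connect unstable and stable curves. We construct $I$ in Section 5, prove Theorem \ref{t1} in Section 6, and derive Theorem \ref{t3} in Section 7. Two technical lemmas are proved in the appendices.

The letters $C,c$ stand for positive constants that may change from line to line. They depend only on $K$ unless other parameters have been fixed.

\section{Hyperbolicity and good orbit segments}

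For a scatterer $\alpha$, let $M_\alpha=\partial\alpha\times[-\pi/2,\pi/2]$, with coordinates $(r,\varphi)$. The collision map $T$ acts on the disjoint union $M$ of these cylinders and preserves the infinite measure $d\mu=\cos\varphi\,dr\,d\varphi$. The time reversal $\iota(r,\varphi)=(r,-\varphi)$ preserves $\mu$, and $\iota T\iota=T^{-1}$. We write $q_n(x)$ for the position of $T^nx$ and $t_n(x)$ for the time of that collision. Free flights have length between $1/K$ and $K$, so at most $Cn^2$ scatterers can be reached in $n$ collisions. The singular set $S$ consists of the $x$ with $\cos\varphi(x)=0$ or $\cos\varphi(Tx)=0$. We say that $T^n$ is smooth on a set if its images at times $0,\dots,n-1$ avoid $S$.

An \emph{unstable curve} is a $C^1$ curve with slope $d\varphi/dr$ in $[1/K,2K]$. Its image under $\iota$ is a \emph{stable curve}. The length $|W|$ of such a curve is comparable to the distance between its ends. A \emph{u-curve} is a smooth forward image, possibly at time zero, of a $C^2$ unstable curve with $|d^2\varphi/dr^2|\le B$. Here $B$ is a large constant. An \emph{s-curve} is the image of a u-curve under $\iota$. We write $J_WT^n$ for the expansion of arclength along $W$.

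We use four known facts. Estimates (F1)--(F3) are in \cite[Chapters 4, 5 and 7]{cm}; see \cite{syz} for their uniformity under (T1)--(T3). They are obtained by iterating bounds for a single collision, so they apply in the plane as on the torus. Absolute continuity in the plane and (F4) are in \cite[Sections 3 and 4]{l1} and \cite[Theorems 2.3 and 2.4]{l2}. None of these facts requires recurrence.

\begin{itemize}
\item[(F1)] Smooth images of unstable curves are unstable, $J_WT^n\ge c\Lambda^n$ with $\Lambda>1$, and $\|D_xT\|\le C/\cos\varphi(Tx)$. The curvature of u-curves is uniformly bounded. On a u-curve $W$, the derivative of $\log J_WT(x)$ with respect to arclength on $TW$ is at most $C/\cos\varphi(Tx)$ in modulus.

\item[(F2)] A \emph{standard family} is a mixture $\G=\int\nu_a\,da$ of finite measures with regular densities on homogeneous u-curves $W_a$. Each density is uniformly comparable to its mean. The class is preserved by $T$ and by restriction to subarcs. If $Z(\G)=\int\nu_a(W_a)|W_a|^{-1}da$, then for some $\vartheta<1$
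$$Z(T^n_*\G)\le C\big(\vartheta^nZ(\G)+\G(M)\big).$$
The measure $\mu|_{M_\alpha}$ is a standard family with $Z\le C$. So is arclength on a u-curve in $\{\cos\varphi\ge\eps_0\}$, with $Z\le C(\eps_0)$.

\item[(F3)] Almost every $x$ has a stable manifold $W^s(x)$, the maximal open curve through $x$ whose forward images are all stable curves avoiding $S$. These manifolds form an absolutely continuous lamination, and (F1) applies to $W^u(x)=\iota W^s(\iota x)$. On a u-curve in $\{\cos\varphi\ge\eps_0\}$, the points whose stable manifold does not extend by $\eps$ on both sides have total length at most $C(\eps_0)\eps$. If two u-curves in $\{\cos\varphi\ge1/2\}$ are $\eps$-close in $C^1$, then, outside subsets of length $C\eps$, sliding along stable manifolds is a bijection between them with Jacobian $1+O(\eps^{1/3})$.

\item[(F4)] Let $g$ be defined on a set $A$ of full measure in $M_\alpha$. If $g(x)=g(y)$ whenever $x,y\in A$ lie on one stable or unstable manifold, then $g$ is almost everywhere constant.
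\end{itemize}

A \emph{hub} is an orbit of period two avoiding $S$. It is hyperbolic and invariant under $\iota$. A \emph{stable arc} of a hub is an open arc that is mapped smoothly, by an iterate of $T$, into its local stable manifold. Unstable arcs are defined by reversal.

Every scatterer $\alpha$ carries a hub $h_\alpha$, given by the shortest segment to a nearest scatterer $\alpha'$. Indeed, a point of this segment at distance $s$ from $\alpha'$ is at distance at least $\max(s,1/K-s)\ge1/(2K)$ from any third scatterer. Thus $T$ has uniform $C^2$ bounds near $h_\alpha$. Let $V_\alpha\subset M_\alpha$ be the local stable manifold of $h_\alpha$ of a fixed small length $2\ell_0$, centered at the periodic point. For $B$ large, $V_\alpha$ and its translates are s-curves.

We measure how close a flight is to being singular by
$$\rho(x)=\min\{1,\,d(x,S),\,d(\iota Tx,S)\},\qquad \rho_j(x)=\rho(T^jx).$$
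The \emph{segment} $(x,n)$ is the orbit $x,\dots,T^nx$. Its reverse is $(\iota T^nx,n)$, and $\rho_j(\iota T^nx)=\rho_{n-1-j}(x)$. Put $\eta=\frac13\log\Lambda$. The segment is \emph{$L$-good at the end} if
$$\rho_j(x)\ge e^{-L-\eta(n-1-j)}\qquad(0\le j<n).$$
It is \emph{$L$-good} if both it and its reverse are $L$-good at the end. Let $B_m$ be the set of $x$ such that none of $(x,1),\dots,(x,m)$ is $L$-good at the end, with $B_0=M$.

A set $U\subset M$ is \emph{$(N,\eps)$-thin} if its intersection with each u-curve is covered by at most $N$ subarcs of total length at most $\eps$.

\begin{lemma}\label{rare}
Let $\G$ be a standard family.
\begin{itemize}
\item[(i)] $\G(\rho_j\le\eps)\le CZ(\G)\sqrt\eps$ for all $j\ge0$.
\item[(ii)] If $U$ is $(N,\eps)$-thin, the points visiting $U$ more than $C\eps n$ times before time $n$ have $\G$-measure at most $C'Z(\G)e^{-c'n}$. Here $C',c'>0$ depend only on $K,N,\eps$.
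\item[(iii)] There is $b>0$ such that, for every large integer $L$, $\G(B_m)\le CZ(\G)e^{-bm}$ for all $m$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{arc}
There is $C_0$, and for each $L$ there is $\delta_L>0$, with the following property. Let $(x,n)$ be $L$-good at the end and let $\delta\le\delta_L$. Let $W$ be a u-curve extending by more than $C_0\Lambda^{-n}\delta$ on both sides of $x$. Then $T^n$ maps a subarc $W_x\ni x$ smoothly onto a u-curve of length $2\delta$ centered at $T^nx$. For $y\in W_x$,
$$d(T^jy,T^jx)\le C_0\Lambda^{j-n}\delta\quad(j\le n),\qquad \rho_j(y)\ge\rho_j(x)/2\quad(j<n).$$
As a function on $T^nW_x$, $\log J_WT^n$ has Lipschitz constant at most $C(L)$ and oscillation at most $\log2$.
\end{lemma}

The proofs are in Appendices A and B. We now fix an integer $L$ so large that Lemma \ref{rare}(iii) and the following statements hold. The first two follow by summing Lemma \ref{rare}(i) over $j$.
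\begin{itemize}
\item[(G1)] For all $\alpha$ and $n$, the segment $(x,n)$ is $L$-good for at least $99\%$ of the $\mu$-measure of $M_\alpha$.
\item[(G2)] On a u-curve of length $\ell_0$ in $\{\cos\varphi\ge1/2\}$, at least half of the points satisfy $\rho_j>e^{-L-\eta j}$ for all $j\ge0$.
\item[(G3)] On $V_\alpha$ we have $\rho_j\ge e^{-L}$ for all $j\ge0$.
\end{itemize}
We then fix $\delta\le\delta_{L+2}$, much smaller than $e^{-L}$ and $\ell_0$. Both $L$ and $\delta$ depend only on $K$. A \emph{leaf} will mean a straight segment of slope one crossing a cylinder from bottom to top.

\section{Local equilibrium and proof of Theorem \ref{t2}}

A \emph{rooted table} is a table in which one scatterer, the root, has its centroid at the origin. We identify all cylinders by using normalized arclength from the lowest point of the scatterer. The normalized restrictions of $\mu$ then become a single probability $\bar\mu$. Let $\X$ be the compact space of pairs $(\omega,x)$, where $\omega$ is a rooted table and $x$ lies in the cylinder of the root. The map $\hat T:\X\to\X$ applies $T$ and moves the root to the scatterer just hit. The set $\{x\in S\}$ is closed in $\X$, the map $\hat T$ is continuous outside it, and $\rho$ is lower semicontinuous on $\X$.

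\begin{proposition}\label{equil}
Let $n_i\to\infty$. For each $i$ take a table, a scatterer $\alpha_i$, and a set $A_i\subset M_{\alpha_i}$ with $\mu(A_i)\ge e^{-o(n_i)}$. Let $Q_i$ be the law on $\X$ of $\hat T^jx$, where $x$ has law $\mu(\cdot\,|A_i)$ and $j$ is independent and uniform in $\{0,\dots,n_i-1\}$. Then every weak limit point $Q$ of $(Q_i)$ is $\hat T$-invariant and has the form $Q_0\otimes\bar\mu$.
\end{proposition}

\proof Let $Q_0$ be the marginal of $Q$ on rooted tables.

\emph{Step 1: $Q\ll Q_0\otimes\bar\mu$.} By inner regularity it suffices to show that $Q(E)=0$ when $E$ is compact and all its fibers are null. Fix $\eps>0$. Each fiber lies in the interior of a finite union of dyadic rectangles of relative area at most $\eps^2$, and the same union serves for all nearby tables. By compactness, $E$ has an open neighborhood $O$ each of whose fibers is covered by at most $\eps^2m^2$ cells of one $m\times m$ grid. We take the cells half-open, and $m\ge1/\eps$.

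Consider such a collection of cells. A decreasing chain is a sequence of distinct cells moving weakly to the right and weakly downwards. Remove decreasing chains of at least $\eps m$ cells for as long as possible. At most $\eps m$ chains are removed. A u-curve meets boundedly many cells of each chain, because its slope is bounded away from $0$ and $\infty$ and it winds around the cylinder boundedly many times. An s-curve meets at most $C\eps m$ of the remaining cells, because the cells it meets in one winding form a decreasing chain.

In a given table, do this on every scatterer. The subset of $M$ corresponding to $O$ is then contained in $U'\cup U''$, where $U'$ and $\iota U''$ are $(C\eps m,C\eps)$-thin. Lemma \ref{rare}(ii) controls the visits to $U'$. It also controls the visits to $U''$, if we reverse the orbit and sum over the $Cn^2$ possible final scatterers. Therefore
$$Q_i(O)\le C\eps+C'n_i^2e^{-c'n_i}/\mu(A_i).$$
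Since $O$ is open, $Q(E)\le C\eps$. Hence $Q(E)=0$.

In particular, $\hat T$ is continuous $Q$-almost everywhere. As $\hat T_*Q_i-Q_i\to0$, the measure $Q$ is invariant.

\emph{Step 2: the density is constant on fibers.} Changes of root are described by countably many partial Borel bijections $\sigma_k$. Each moves the root to the scatterer, if there is one, whose centroid lies in a given small rational disc. The measure $Q_0'=\sum_k2^{-k}(\sigma_k)_*Q_0$ dominates $Q_0$ and is quasi-invariant under changes of root. Write $Q=g\,(Q_0'\otimes\bar\mu)$. The invariance of $Q$ and of $\mu$ gives, almost everywhere,
\begin{equation}\label{rn}
g(\hat T^n(\omega,x))=\Delta\cdot g(\omega,x),
\end{equation}
where $\Delta\in(0,\infty)$ depends only on $\omega$ and on the scatterer reached at time $n$. This factor is therefore constant along stable manifolds.

We omit $\omega$ from the notation. When $g(x)>0$, let $o_r(x)$ be the supremum of
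$$\frac1{|V|}\int_V\min\{1,|g(y)/g(x)-1|\}\,dy$$
over arcs $V\subset W^s(x)$ containing $x$ and of length at most $r$. By absolute continuity and Lebesgue differentiation, $o_r\to0$ $Q$-almost everywhere as $r\to0$. Since $Q$ is invariant, $o_{C\Lambda^{-n}}(\hat T^nx)$ tends to zero in probability, and so almost surely along a subsequence.

By Lemma \ref{rare}(i) and the Borel--Cantelli lemma, almost every $x$ satisfies
\begin{equation}\label{slow}
\rho_j(x)\ge c(x)e^{-\eta j}\qquad(j\ge0).
\end{equation}
By (F1), the maps $T^n$ then have distortion bounded independently of $n$ on each compact arc $V\ni x$ of $W^s(x)$. Together with (\ref{rn}) this gives
$$\int_V\min\{1,|g(y)/g(x)-1|\}\,dy\le C(x,V)\,o_{C\Lambda^{-n}}(\hat T^nx).$$
Thus, for almost every $x$ with $g(x)>0$, we have $g=g(x)$ almost everywhere on $W^s(x)$. It follows that on almost every stable manifold $g$ is essentially constant, the constant possibly being zero. The same argument with $\hat T^{-1}$ applies to unstable manifolds. By (F4), $g$ depends only on $\omega$. \qed

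We now prove Theorem \ref{t2}. We claim that for each $\eps>0$, uniformly over tables and scatterers,
\begin{equation}\label{lln}
\mu\big(x\in M_\alpha:\ |q_n-q_0|\ge\eps n\big)\le C_\eps e^{-c_\eps n}.
\end{equation}
Otherwise there are sets $A_i$ as in Proposition \ref{equil}, and a unit vector ${\bf e}$, with ${\bf e}\cdot(q_{n_i}-q_0)\ge\eps n_i/2$ on $A_i$. The function $q_1-q_0$ on $\X$ is bounded and $Q$-almost everywhere continuous, so $\int{\bf e}\cdot(q_1-q_0)\,dQ\ge\eps/2$. But $Q=Q_0\otimes\bar\mu$ is invariant under $\iota\hat T$, which changes the sign of $q_1-q_0$. This contradiction proves (\ref{lln}).

At the first collision, an initial law becomes a measure bounded by a multiple of $\mu$ on finitely many cylinders. For large $t$, the event $|q(t)|\ge\eps t$ implies $|q_n-q_0|\ge\eps n/(2K)$ for some $n\ge t/(2K)$. Summing (\ref{lln}) over these $n$ finishes the proof. \qed

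\section{Connecting unstable and stable curves}

In a periodic table the proposition below follows from mixing. Here we do not even know that a typical orbit returns to its starting scatterer. We use Proposition \ref{equil} to find hubs far along the orbit, and we pull their stable arcs back.

\begin{lemma}\label{approx}
In every table, for almost every $x$, each compact arc $V\subset W^s(x)$ is a uniform limit of stable arcs of hubs.
\end{lemma}

\proof Choose $\eps>0$ so small that an unstable curve extending by $\delta/2$ on both sides of a point crosses every stable curve of length at least $2\delta$ whose midpoint is within $2\eps$ of that point. Let $O\subset\X$ be the set of points at distance less than $\eps$ from the midpoint of a stable arc of a hub, of length greater than $2\delta$. Hubs and compact parts of their stable arcs persist when the table is perturbed, so $O$ is open. Hence so is
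$$O_k=\{x\in O:\ \rho_j(\iota x)>e^{-L-\eta j}\text{ for }0\le j<k\}.$$
Apply (G2) to the reversed images of the vertical translates, by less than $\eps$, of the middle half of $V_\alpha$. It shows that every fiber of $O_k$ has $\bar\mu$-measure at least some $c_*>0$, independent of $k$.

Call $n$ \emph{suitable} for $x$ if $\hat T^nx\in O$ and $(x,n)$ is $L$-good at the end. Suppose that the points of a set $A\subset M_\alpha$ of positive measure have only finitely many suitable times. Proposition \ref{equil} gives
$$\liminf_{N\to\infty}\frac1N\sum_{n<N}\mu(x\in A:\ \hat T^nx\in O_k)\ge c_*\mu(A).$$
If $\hat T^nx\in O_k$ and $n$ is not suitable, then $\rho_{n-1-j}(x)<e^{-L-\eta j}$ for some $k\le j<n$. By Lemma \ref{rare}(i) this event has measure at most $Ce^{-\eta k/2}$. For large $k$ we have a contradiction. Thus almost every $x$ has arbitrarily large suitable times.

Take such an $x$ satisfying (\ref{slow}), and a large suitable time $n$. Let $V'$ be the stable arc provided by $\hat T^nx\in O$. For $y\in V$ we have $d(T^jy,T^jx)\le C\Lambda^{-j}$. By (\ref{cont}) in Appendix B, $\rho_j(y)\ge\rho_j(x)/2$ for all $j$ beyond some $j_0$. For $j\le j_0$, $\rho_j$ is bounded below on $V$. So, if $n$ is large enough, every $(y,n)$ with $y\in V$ is $(L+1)$-good at the end.

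Apply Lemma \ref{arc} to the leaf through $y$. The image of the resulting arc crosses $V'$ at a unique point $T^ny'$, and $d(y,y')\le C\Lambda^{-n}$. By transversality $y'$ depends continuously on $y$. The points $y'$ thus trace out a stable arc of a hub, within $C\Lambda^{-n}$ of $V$. \qed

\begin{proposition}\label{connect}
For all $\eps,R>0$ there is $N$ such that the following holds in every table. Let $W$ be a u-curve and $V$ an s-curve, both of length at least $\eps$, on scatterers at distance at most $R$. Then there are $n\le N$ and $x\in W$, at distance at least $1/N$ from the ends of $W$, with $T^nx\in V$ and $\rho_j(x)\ge1/N$ for $j<n$.
\end{proposition}

\proof First fix the table. Write $h\sim h'$ if an unstable arc of the hub $h$ crosses a stable arc of $h'$. This relation is reflexive. It is symmetric by time reversal, and transitive by the inclination lemma.

Call $x$ typical if Lemma \ref{approx} and its reversed version hold at $x$. Suppose that stable arcs of hubs $h_k$ converge to an arc of $W^s(x)$, and that unstable arcs of hubs $h'_l$ converge to an arc of $W^u(x)$, with $x$ interior to both limits. These arcs cross for all large $k$ and $l$, so $h'_l\sim h_k$. Hence all such sequences eventually lie in one equivalence class $\mathcal H(x)$.

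If two typical points lie on one stable or unstable manifold, an arc containing both shows that their classes agree. By (F4), $\mathcal H$ is almost everywhere constant on each cylinder. Moreover $\mathcal H(Tx)=\mathcal H(x)$ almost everywhere. A generic straight segment between two scatterers joins them through finitely many nonsingular free flights. It follows that $\mathcal H$ is almost everywhere equal to a single class $\mathcal H_0$.

Let $W$ be any unstable curve, and take an interior point. For small $s$ there is a straight segment of length $s$, parallel to the tangent at that point and within $o(s)$ of $W$, almost all of whose points are typical with class $\mathcal H_0$. By (F3), one of these points in the middle half of the segment has a stable manifold extending by $cs$ on both sides, with $c$ independent of $s$. This manifold crosses $W$. By Lemma \ref{approx}, $W$ therefore crosses a stable arc of a hub $h\in\mathcal H_0$.

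In the same way, any stable curve $V$ crosses an unstable arc of a hub $h'\in\mathcal H_0$. Since $h\sim h'$, two applications of the inclination lemma give an interior point $x\in W$ and a time $n$ such that $T^n$ is smooth near $x$ and $T^nx$ is interior to $V$.

Finally, suppose that no $N$ works. Take a sequence of counterexamples, rooted at the scatterer of $W$. Along a subsequence the tables converge and, by the curvature bound in (F1), the curves converge in $C^1$. The crossing just constructed for the limit is transversal and nonsingular. It persists along the subsequence with uniform bounds, which is a contradiction. \qed

By (\ref{cont}) and (F1), $T^n$ maps a neighborhood of this point $x$ in $W$ smoothly, with expansion at most $C(N)$, onto a u-curve extending by $c(N)$ on both sides of $T^nx$.

\section{Construction of the rate function}

A \emph{reference curve} is a u-curve of length $2\delta$. Let $W$ be a u-curve, $\beta$ a scatterer and $J$ an open interval. A \emph{transfer} of $W$ to $\beta$ with times in $J$ is a finite family of disjoint compact arcs $W_i$ in the interior of $W$, together with integers $n_i\ge1$, such that $T^{n_i}$ maps $W_i$ smoothly onto a reference curve in $M_\beta$, and $t_{n_i}\in J$ on $W_i$. Its \emph{weight} is
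$$\sum_i\ \min_{W_i}\ (J_WT^{n_i})^{-1}.$$
The total length of the arcs is at least $2\delta$ times the weight.

Let $w(\alpha,\beta;J)$ be the infimum, over reference curves $W\subset M_\alpha$, of the supremum of these weights. We write $w(\alpha,\beta;t)$ when $J=(-\infty,t)$. Transfers can be composed, so
\begin{equation}\label{super}
0\le w\le1,\qquad w(\alpha,\zeta;J+J')\ge w(\alpha,\beta;J)\,w(\beta,\zeta;J').
\end{equation}
The supremum is lower semicontinuous in the table and the curve. Hence $w$ is universally measurable in the table.

\begin{lemma}\label{basic}
For all $\eps,R>0$ there is $C'$ such that every u-curve of length at least $\eps$, on a scatterer within distance $R$ of $\beta$, has a transfer to $\beta$ with times less than $C'$ and weight at least $1/C'$.
\end{lemma}

\proof Connect the curve to $V_\beta$ by Proposition \ref{connect}. By (G3), we may then apply Lemma \ref{arc} for a large fixed even number of further steps. The total expansion is bounded by (F1). \qed

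The next lemma turns a set of good orbits into a transfer that starts from an arbitrary reference curve.

\begin{lemma}\label{transfer}
Let $n\ge1$ and $G\subset M_\alpha\cap T^{-n}M_\beta$. Suppose that for every $x\in G$ the segment $(x,n)$ is $(L+1)$-good and $t_n(x)$ lies in an interval $J$. Then, with $J'=J+(-C,C)$,
$$w(\alpha,\beta;J')\ge c\,\mu(G),\qquad w(\beta,\alpha;J')\ge c\,\mu(G).$$
\end{lemma}

\proof The second bound is the first one for $\iota T^nG$. By Lemma \ref{basic} we may assume that $n$ exceeds any given constant.

Choose a leaf $W^0\subset M_\alpha$ with $|W^0\cap G|\ge c\mu(G)$. Cover this intersection by the arcs $W^0_x$ of Lemma \ref{arc}, and extract finitely many disjoint ones of comparable total length. Their base points $x_i\in G$ satisfy
\begin{equation}\label{sumJ}
\sum_i J_{W^0}T^n(x_i)^{-1}\ge c\mu(G).
\end{equation}
Apply Lemma \ref{arc} to the reverse of $(x_i,n)$. We get an s-curve $V_i$ of length $2\delta$, centered at $x_i$, on which $T^n$ has distortion at most $2$. For $y\in V_i$ the segment $(y,n)$ is $(L+2)$-good, and $d(T^jy,T^jx_i)\le C_0\Lambda^{-j}\delta$ for $j\le n$.

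Let $W\subset M_\alpha$ be a reference curve. By Proposition \ref{connect}, for some $k_i\le N$ a piece of $T^{k_i}W$ crosses $V_i$ at a point $y_i$ and extends by a constant on both sides. Since $n$ is large, Lemma \ref{arc} applies to this piece and to $(y_i,n)$. It gives an arc $W_i\subset W$ that $T^{k_i+n}$ maps onto a reference curve in $M_\beta$. On $W_i$ the flight time differs from $t_n(x_i)$ by at most $C$, because $k_i$ is bounded and the distances between corresponding collision points have a bounded sum.

We next compare expansions. On $V_i$ we have $|\det DT^n|=\cos\varphi/\cos(\varphi\circ T^n)$, which lies between two positive constants. Stable and unstable directions are uniformly transversal. The expansion of any unstable vector at $y\in V_i$ is therefore comparable to $J_{V_i}T^n(y)^{-1}$. By the distortion bounds,
$$J_WT^{k_i+n}\le C\,J_{W^0}T^n(x_i)\quad\text{on }W_i.$$

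It remains to make the $W_i$ disjoint. At the cost of a factor $N+1$ in (\ref{sumJ}), we may assume that all $k_i$ are equal. If $W_i$ meets $W_{i'}$, then
$$d(T^jx_i,T^jx_{i'})\le4C_0\delta\Lambda^{-\min(j,n-j)}\qquad(0\le j\le n).$$
Consider the arc of $W^0$ between $x_i$ and $x_{i'}$. If $T^j$ is smooth on it, its image is an unstable curve, whose length is comparable to the distance above. For $j<n$ this length is less than $\rho_j(x_i)$, by the choice of $\delta$, so the image avoids $S$. By induction $T^n$ is smooth on the arc, and its image has length at most $C\delta$.

The curves $T^nW^0_{x_{i'}}$ are disjoint and have length $2\delta$. So, for given $i$, there are only boundedly many such $i'$. We can therefore select disjoint arcs $W_i$ that retain a fixed fraction of (\ref{sumJ}). \qed

For $z\in\R^2$, let $\alpha(z)$ be the nearest scatterer, ties being broken by the lexicographic order of centroids. Put
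$$a(z,z';t)=-\log w(\alpha(z),\alpha(z');t).$$
This cost is nonnegative and nonincreasing in $t$. By (\ref{super}) and Lemma \ref{basic}, there is $C_1$ such that
\begin{equation}\label{sub}
\begin{gathered}
a(z,z'';t+t')\le a(z,z';t)+a(z',z'';t'),\\
a(z,z';t)\le C_1(1+|z-z'|)\quad\text{if }t\ge C_1(1+|z-z'|).
\end{gathered}
\end{equation}
Let $\mathcal C=\{(y,s)\in\R^2\times\R:\ s>C_1|y|\}$.

\begin{proposition}\label{shape}
There is a convex function $I$ on $\{|v|<1/C_1\}$, with $0\le I(v)\le C_1|v|$, such that the following holds for almost every table. Whenever $(z_t,s_t)/t\to(y,s)\in\mathcal C$,
$$a(0,z_t;s_t)/t\longrightarrow f(y,s):=sI(y/s).$$
Moreover, $f(y,s)\le\EE\,a(0,y;s)$ if $y\in\Z^2$ and $s\ge C_1(1+|y|)$.
\end{proposition}

\proof Let $(y,s)\in\mathcal C$ be rational. By (\ref{sub}) and Kingman's theorem, $a(0,my;ms)/m$ converges almost surely and in mean, as $m$ runs over the multiples of a suitable integer. Call the limit $f_\omega(y,s)$, and put $f=\EE f_\omega$. On rational points $f$ is homogeneous and subadditive, and $0\le f\le C_1|y|$. It thus extends to a continuous convex function on $\mathcal C$. Set $I=f(\cdot,1)$.

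Moving both endpoints by a fixed vector $z$ costs a bounded amount and takes a bounded time. Hence $f_{\omega-z}(y,s')\le f_\omega(y,s)$ for $s'>s$. The right limit $f_\omega(y,s+)$ is therefore translation invariant, and so almost surely constant. It is at most $f_\omega(y,s)$, and it has the same mean because $f$ is continuous. Thus $f_\omega=f$ almost surely at all rational points.

Given any $(y,s)\in\mathcal C$, choose rational points $(y^\pm,s^\pm)$ close to it, with $(y,s)-(y^-,s^-)$ and $(y^+,s^+)-(y,s)$ in $\mathcal C$. By (\ref{sub}), all limit points of $a(0,z_t;s_t)/t$ lie between $f(y^+,s^+)-C_1|y^+-y|$ and $f(y^-,s^-)+C_1|y-y^-|$. This proves the convergence. The last assertion follows from subadditivity. \qed

The following estimate says that slow travel costs almost nothing per unit distance. It is what will allow us to discard the bad ends of an orbit.

\begin{proposition}\label{flat}
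There are $\kappa,C>0$, depending only on $K$, with $I(v)\le C|v|^{1+\kappa}$.
\end{proposition}

\proof We show that particles released far apart have overlapping distributions after a time polynomial in their distance. We then follow one of them forwards and the other backwards.

\emph{Step 1: entropy.} Let $n$ be large and $k=\lceil\log^2n\rceil$. Let $\xi(x)$ be the empirical distribution of the scatterers hit at times $1,\dots,n$, and let $\|\cdot\|$ denote the $\ell^1$ norm. The function $\xi$ is constant on stable manifolds, and
\begin{equation}\label{shift}
\|\xi\circ T^i-\xi\|\le2i/n.
\end{equation}
Let $\mathcal F_j$ be the partition of the leaves into maximal arcs on which $T^j$ is smooth, and let $\xi_j$ be the conditional $\mu$-expectation of $\xi$ given $\mathcal F_j$. On $M_\alpha$ this is a martingale of probability vectors supported on $Cn^2$ points. The mean decrease of Shannon entropy from $\xi_j$ to $\xi_{j+k}$ equals the mean relative entropy of $\xi_{j+k}$ with respect to $\xi_j$. By Pinsker's inequality,
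$$\sum_{j\in k\mathbb N}\int_{M_\alpha}\|\xi_{j+k}-\xi_j\|^2d\mu\le C\log n.$$
Write $\alpha\in\Box$ if the centroid of $\alpha$ lies in $[0,1)^2$. There is thus a deterministic $j\in[k,\sqrt n]$ such that
$$\EE\sum_{\alpha\in\Box}\int_{M_\alpha}\|\xi_{j+k}-\xi_j\|\,d\mu\le n^{-1/5}.$$
Split each integral according to the unit square containing the centroid of the scatterer hit at time $j$, and translate that square back to $\Box$. By stationarity, the left side equals $\EE\sum_{\beta\in\Box}\mathcal E(\beta)$, where
$$\mathcal E(\beta)=\int_{T^{-j}M_\beta}\|\xi_{j+k}-\xi_j\|\,d\mu .$$
Consequently, for $z\in\Z^2$,
\begin{equation}\label{calm}
\PP\big(\mathcal E(\alpha(z))>n^{-1/6}\big)\le Cn^{-1/30}.
\end{equation}

If $(x,j)$ is $L$-good, let $W_x$ be the arc of its leaf given by Lemma \ref{arc}, equipped with the conditional measure of $\mu$. The function $\xi_j$ is constant on $W_x$. Call $x$ \emph{quiet} if the mean of $\|\xi_{j+k}-\xi_j\|$ over $W_x$ is at most $n^{-1/7}$.

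Suppose that $\mathcal E(\beta)\le n^{-1/6}$. By (G1) and reversal, $(x,j)$ is $L$-good on $99\%$ of $T^{-j}M_\beta$. A covering with multiplicity two on each leaf shows that the good points which are not quiet have measure at most $2n^{1/7}\mathcal E(\beta)$. Hence at least $98\%$ of $T^{-j}M_\beta$ is quiet.

\emph{Step 2: comparison through a hub.} Fix $R$. We claim that there is $c_2>0$ such that
\begin{equation}\label{compare}
\|\xi_j(x)-\xi_j(x')\|\le n^{-c_2}
\end{equation}
whenever $x,x'$ are quiet and $T^jx,T^jx'$ lie on scatterers at distance at most $R$.

Each element of $\mathcal F_{j+k}$ occupies a fraction at most $C\Lambda^{-k}$ of $W_x$, and at most two elements straddle the ends of a given subarc. So, on a subarc of $W_x$ of relative measure $u$, the mean of $\xi$ is within $Cn^{-1/7}/u$ of $\xi_j(x)$.

Let $\beta$ be the scatterer of $T^jx$. Connect both $T^jW_x$ and $T^jW_{x'}$ to $V_\beta$ by Proposition \ref{connect}, and iterate $2m$ more times. The inclination lemma at $h_\beta$ has a uniform exponential rate. Thus, for some $\theta<1$, the two images contain arcs $\Gamma,\Gamma'$ of length $\theta^m$ which are $C\theta^{2m}$-close in $C^1$ to the same arc of the local unstable manifold of $h_\beta$. Their preimages in $W_x$ and $W_{x'}$ have relative measure at least $e^{-Cm}$.

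By Lemma \ref{arc} and (F1), the transported densities on $\Gamma$ and $\Gamma'$ are constant up to factors $1+O(\theta^m)$. Since $\xi$ is constant on stable manifolds, (F3) shows that its means over these arcs differ by at most $C\theta^{2m/3}$. Using also (\ref{shift}), we obtain
$$\|\xi_j(x)-\xi_j(x')\|\le Ce^{Cm}n^{-1/7}+C\theta^{2m/3}+C(j+m)/n.$$
Taking for $m$ a small multiple of $\log n$ proves (\ref{compare}).

\emph{Step 3: overlap.} Fix $0<\kappa<\min(c_2,1/60)$ and let $\ell=\lfloor n^\kappa\rfloor$. Let ${\bf e}$ be one of the four unit vectors of $\Z^2$, and put $\beta_i=\alpha(i{\bf e})$. We take for $R$ a bound on the distance between consecutive $\beta_i$. By (\ref{calm}), outside an event of probability $C\ell n^{-1/30}$, we have $\mathcal E(\beta_i)\le n^{-1/6}$ for $0\le i\le\ell$. Assume this, and choose a quiet point $x_i\in T^{-j}M_{\beta_i}$ for each $i$.

Let $\Pi_i$ be the mean of $\xi$ over $M_{\beta_i}$. The set $T^{-j}M_{\beta_i}$ is a union of elements of $\mathcal F_j$. By (\ref{shift}), $\Pi_i$ is therefore within $2j/n$ of the mean of $\xi_j$ over this set. As $98\%$ of the set is quiet, (\ref{compare}) gives $\|\Pi_i-\xi_j(x_i)\|\le0.04+o(1)$. Applying (\ref{compare}) to consecutive $x_i$, we conclude that $\|\Pi_0-\Pi_\ell\|\le0.1$.

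The two distributions thus have common mass at least $0.95$. By (G1), discarding the segments that are not $L$-good removes at most $0.02$ of it. Hence there are a scatterer $\zeta$ and times $n',n''\le n$ such that the $L$-good segments of length $n'$ from $\beta_0$ to $\zeta$, and those of length $n''$ from $\beta_\ell$ to $\zeta$, each have measure at least $cn^{-2}$. Lemma \ref{transfer} and (\ref{super}) give $w(\beta_0,\beta_\ell;C_2n)\ge cn^{-4}$ for a large constant $C_2$.

On the exceptional event we use (\ref{sub}). Altogether,
$$f(\ell{\bf e},C_2n)\le\EE\,a(0,\ell{\bf e};C_2n)\le C\log n+C\ell^2n^{-1/30}\le C\log n.$$
By convexity, $I(v)\le C(\log n)/n$ for $|v|\le cn^{\kappa-1}$. Since $1/(1-\kappa)>1+\kappa$, the proposition follows. \qed

\section{Proof of Theorem \ref{t1}}

Fix a table for which Proposition \ref{shape} holds.

\medskip\noindent{\bf Lower bound}. Let $|v|<1/C_1$, let $\eps>0$, and fix a large $n$. By (G1), for each $\alpha$ there is $\beta$ such that the $L$-good segments of length $n$ from $\alpha$ to $\beta$ have measure at least $cn^{-2}$. The two bounds of Lemma \ref{transfer} give a loop:
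\begin{equation}\label{loop}
w\big(\alpha,\alpha;(n/K,3Kn)\big)\ge cn^{-4}.
\end{equation}

The law of the first collision under $\nu$ dominates a multiple of $\mu$ on a small parallelogram foliated by straight u-curves. Transfer each of these curves to $\alpha(0)$ by Lemma \ref{basic}. Then transfer to $\alpha(tv)$, arriving before total time $t$. Finally, perform $\lceil Kt/n\rceil$ loops (\ref{loop}). The loops last at least until time $t$, and during them the particle stays within $Cn$ of $tv$. For large $t$ we get
$$\nu\big(|q(t)/t-v|<\eps\big)\ge c_\nu\, e^{-a(0,tv;\,t-C_\nu)}(cn^{-4})^{\lceil Kt/n\rceil}.$$
Letting $t\to\infty$ and then $n\to\infty$ yields
\begin{equation}\label{lower}
\liminf_{t\to\infty}\frac1t\log\nu\big(|q(t)/t-v|<\eps\big)\ge-I(v).
\end{equation}

\medskip\noindent{\bf Upper bound}. Let $b$ be as in Lemma \ref{rare}(iii). By Proposition \ref{flat} we can fix $D>C_1K$ such that
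\begin{equation}\label{D}
I(u)\le b/(2D)\quad\text{for }|u|\le K/D.
\end{equation}
For small $v$, let $\lambda$ be a subgradient of $I$ at $v$, and put $\chi=\lambda\cdot v-I(v)$. By convexity and Proposition \ref{flat},
$$|\lambda|\le C|v|^\kappa,\qquad 0\le\chi\le|\lambda||v|,\qquad f(y,s)\ge\lambda\cdot y-\chi s\quad\text{on }\mathcal C.$$
Choose $v_0$, depending only on $K$, such that for $|v|\le v_0$
\begin{equation}\label{v0}
K|\lambda|+D\chi\le b/2,\qquad |v|+KI(v)/b<1/(2C_1).
\end{equation}
Let $|v|\le v_0$ and $\eps<1/(2C_1)$. Let $E_t(v,\eps)$ be the set of $x\in M$ for which there is $n$ with $t_n(x)\le t$ and $|q_n(x)-tv|\le\eps t$. We prove that, for each fixed $\alpha$,
\begin{equation}\label{upper}
\limsup_{t\to\infty}\frac1t\log\mu\big(M_\alpha\cap E_t(v,\eps)\big)\le-I(v)+|\lambda|\eps.
\end{equation}

For $x$ in this set, take the least such $n$. Let $n_2\le n$ be maximal such that $(x,n_2)$ is $L$-good at the end. Let $n_1\le n_2$ be minimal such that the reverse of $(T^{n_1}x,n_2-n_1)$ is $L$-good at the end. The core $(T^{n_1}x,n_2-n_1)$ is then $L$-good.

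For $n_2<n'\le n$, the segment $(x,n')$ is not $L$-good at the end. The violation cannot occur at a time $j<n_2$, since it would then be a violation for $n_2$ too. The same reasoning applies in reverse, so
$$T^{n_2}x\in B_{n-n_2},\qquad \iota T^{n_1}x\in B_{n_1}.$$

Classify the points $x$ according to $n,n_1,n_2$ and to the scatterers $\beta_1,\beta_2$ hit at times $n_1,n_2$. The number of classes is polynomial in $t$. Let $G\subset M_{\beta_1}$ be the image of one class under $T^{n_1}$. Put $k=n_2-n_1$ and $m=\max(n_1,n-n_2)$. We claim that
\begin{equation}\label{class}
\mu(G)\le Ce^{-bm}\,w(\beta_1,\beta_2;t+C).
\end{equation}
For $k=0$ this follows from Lemmas \ref{rare}(iii) and \ref{basic}. For $k\ge1$, let $G'$ be the set of $y\in M_{\beta_1}\cap T^{-k}M_{\beta_2}$ such that $(y,k)$ is $(L+1)$-good and $t_k(y)\le t+C$.

Suppose first that $m=n-n_2$. On each leaf, cover a compact subset of $G$ with multiplicity at most two by the arcs of Lemma \ref{arc}. These arcs lie in $G'$. Their images are reference curves on which $\cos\varphi$ is bounded below. By Lemma \ref{rare}(iii) and bounded distortion, a fraction at most $Ce^{-bm}$ of each arc is mapped into $B_m$. Hence $\mu(G)\le Ce^{-bm}\mu(G')$. If $m=n_1$, the same argument for the reversed segments gives the same inequality. Lemma \ref{transfer}, applied to $G'$, now proves (\ref{class}).

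Take a sequence of times realizing the upper limit in (\ref{upper}), and a class of largest measure for each of them. Call this upper limit $-H$; we may assume it is finite. Let $z_i$ be the centroid of $\beta_i$. Along a subsequence, $m/t\to\sigma$ and $z_i/t\to y_i$, where
$$|y_1|\le K\sigma,\qquad |y_2-v|\le K\sigma+\eps .$$
If $b\sigma\ge I(v)$, then (\ref{class}) already gives $H\ge I(v)$. Otherwise $(y_2,1)\in\mathcal C$, by (\ref{v0}). For $s>D\sigma$, subadditivity gives
$$a(z_1,z_2;t+C)\ge a(0,z_2;(1+s)t+C)-a(0,z_1;st).$$
By (\ref{class}), Proposition \ref{shape} and (\ref{D}),
$$H\ge b\sigma+f(y_2,1+s)-f(y_1,s)\ge b\sigma+\lambda\cdot y_2-\chi(1+s)-\frac{bs}{2D}.$$
Letting $s$ decrease to $D\sigma$, we find
$$H\ge I(v)-|\lambda|\eps+\sigma\big(b/2-K|\lambda|-D\chi\big).$$
By (\ref{v0}), this proves (\ref{upper}).

\medskip\noindent{\bf Conclusion}. The law of the first collision under $\nu$ is bounded by a multiple of $\mu$ on finitely many cylinders. Cover the closure of $U$ by finitely many small balls. Then (\ref{lower}), (\ref{upper}) and the continuity of $I$ give the limit in Theorem \ref{t1}. Comparing (\ref{lower}) with Theorem \ref{t2} shows that $I(v)>0$ for $v\ne0$.

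It remains to see that $I$ is even. Let $z_t\in\Z^2$ be nearest to $tv$. Foliate a fixed part of $M_{\alpha(0)}$ by reference curves and transfer them to $\alpha(z_t)$. For some $n\le Kt$ we get
$$\mu\big(x\in M_{\alpha(0)}:\ T^nx\in M_{\alpha(z_t)},\ t_n<t\big)\ge ct^{-1}e^{-a(0,z_t;t)}.$$
Reverse these segments and translate the table by $-z_t$. By stationarity, with probability tending to one,
$$\mu\big(M_{\alpha(0)}\cap E_t(-v,\eps)\big)\ge e^{-t(I(v)+\eps)}.$$
Now (\ref{upper}) gives $I(-v)\le I(v)$, and exchanging $v$ and $-v$ gives equality. \qed

\section{Applications: free energy and the Erd\H{o}s--R\'enyi law}

We prove Theorem \ref{t3}. By Theorems \ref{t1} and \ref{t2}, $I(v)\ge\gamma_0$ for $v_0/2\le|v|\le v_0$.

For (i), note that $|q(t)|\le t+C_\nu$. The event $|q(t)|\ge v_0t/2$ therefore contributes $O(e^{(|\lambda|-\gamma_0)t})$ to the integral. This is negligible, because the claimed limit is nonnegative. Cover the disc $\{|v|\le v_0/2\}$ by small balls, on each of which $\lambda\cdot v$ is nearly constant. Theorem \ref{t1} then gives the upper bound. A small ball around a maximizing point gives the lower bound.

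For (ii), let $\mathcal S=\{I\le\gamma\}$ and fix a small $\eps>0$. By Theorems \ref{t1} and \ref{t2}, there is $c'>0$ such that, for large $n$,
$$\nu\big(d(q(n)/n,\mathcal S)>\eps\big)\le e^{-(\gamma+c')n}.$$
The probability that this happens for one of $e^{\gamma n}$ particles is summable in $n$.

Conversely, cover $\mathcal S$ by finitely many balls of radius $\eps$ centered in $\mathcal S$. Since $I$ is convex and $I(0)=0$, each ball contains a point where $I<\gamma$. The probability that all the particles miss this ball is thus at most $\exp(-e^{c''n})$, for some $c''>0$ and large $n$. The Borel--Cantelli lemma completes the proof. \qed

\appendix
\section{Appendix: Repeated visits to thin sets}

Lemma \ref{rare} rests on the following consequence of the growth estimate (F2).

\begin{lemma}\label{multi}
There is $C_*$ with the following property. Let $U_i$ be $(N_i,\eps_i)$-thin for $1\le i\le s$, and let $0\le j_1<\dots<j_s$ satisfy $N_i\vartheta^{j_{i+1}-j_i}\le\eps_i$ for $i<s$. Then, for every standard family,
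$$\G\Big(\bigcap_iT^{-j_i}U_i\Big)\le Z(\G)\prod_i(C_*\eps_i).$$
\end{lemma}

\proof By integration we may assume that $\G$ lives on one curve. Put $\G_1=T^{j_1}_*\G$. Curves have bounded length, so (F2) gives $Z(\G_1)\le CZ(\G)$. Restrict $\G_i$ to the subarcs covering $U_i$. The restricted family has mass at most $C\eps_iZ(\G_i)$, and its $Z$ is at most $CN_iZ(\G_i)$. Let $\G_{i+1}$ be its image after $j_{i+1}-j_i$ steps. By (F2), $Z(\G_{i+1})\le C\eps_iZ(\G_i)$. Iterate this, and use the mass bound at the last step. \qed

\noindent{\bf Proof of Lemma \ref{rare}(i)}. The map $F=\iota T$ is an involution of $M\setminus S$, and $\|D_yF\|\le C/\cos\varphi(Fy)$. Let $d=d(x,S)$. On the ball of radius $d/2$ about $x$, the map $F$ is a diffeomorphism whose inverse has derivative at most $C/d$. The image of this ball therefore contains the ball of radius $cd^2$ about $Fx$. Thus $\rho(x)\ge c\,d(x,S)^2$.

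In each cylinder, $S$ lies in the union of the two boundary circles and of boundedly many decreasing curves, formed by the rays tangent to nearby scatterers. It follows that $\{\rho\le\eps\}$ is $(C,C\sqrt\eps)$-thin. Apply Lemma \ref{multi} with $s=1$. \qed

\noindent{\bf Proof of Lemma \ref{rare}(ii)}. Choose $k\ge1$ with $N\vartheta^k\le\eps$. Put $l=\lceil n/k\rceil$ and $s=\lceil2eC_*\eps l\rceil$. Consider the times in a given residue class modulo $k$. By Lemma \ref{multi}, the points making at least $s$ visits at these times have measure at most
$$Z(\G)\binom ls(C_*\eps)^s\le Z(\G)2^{-s}.$$
Sum over the $k$ classes. \qed

\noindent{\bf Proof of Lemma \ref{rare}(iii)}. By (i), we may ignore orbits that meet $S$. Let $A=\max(1/\eta,1/|\log\vartheta|)$, take $L\ge1+\eta$, and put $d_j=\lfloor-\log\rho_j(x)\rfloor$. If $x\in B_m$, then for each $1\le n\le m$ there is $j<n$ with $d_j\ge L$ and $d_j\ge\eta(n-j)$. So the intervals $[j,j+Ad_j]$, with $j<m$ and $d_j\ge L$, cover $[0,m]$. We can select disjoint ones, with left ends $j_i$, such that $\sum_id_{j_i}\ge m/(2A)$.

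The gaps between the $j_i$ allow us to apply Lemma \ref{multi} to the sets $\{\rho\le e^{-d_{j_i}}\}$. Each choice of times and depths has measure at most
$$Z(\G)\prod_iCe^{-d_{j_i}/2}\le Z(\G)\,e^{-m/(8A)}\prod_iCe^{-d_{j_i}/4}.$$
Summing over all choices, we obtain
$$\G(B_m)\le Z(\G)\,e^{-m/(8A)}\Big(1+\sum_{d\ge L}Ce^{-d/4}\Big)^m.$$
For large $L$ this gives the claim, with $b=1/(16A)$. \qed

\section{Appendix: Unstable curves along good segments}

We first show that
\begin{equation}\label{cont}
d(x,y)\le c\rho(x)^2\quad\Longrightarrow\quad\rho(y)\ge\rho(x)/2.
\end{equation}
The straight segment from $x$ to $y$ stays at distance at least $\rho(x)/2$ from $S$. As long as its image is within $\rho(x)/2$ of $Tx$, (F1) bounds the derivative of $T$ by $C/\rho(x)$. For small $c$ the image therefore never leaves that ball. This proves (\ref{cont}).

\medskip\noindent{\bf Proof of Lemma \ref{arc}}. Let $y$ move away from $x$ along $W$, in either direction. As long as $T^n$ is smooth on the arc $[x,y]$ and $|T^n[x,y]|\le\delta$, (F1) gives
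$$|T^j[x,y]|\le C_0\Lambda^{j-n}\delta .$$
Since $\Lambda=e^{3\eta}$, this is at most $c\rho_j(x)^2$ for all $j<n$, provided that $\delta_L$ is small. By (\ref{cont}), $\rho_j(y)\ge\rho_j(x)/2$. Smoothness is thus not lost before the image reaches length $\delta$, and $W$ is long enough for this length to be reached.

For $y,y'\in W_x$, (F1) bounds the difference between the values of $\log J_WT^n$ by
$$C\sum_{j=1}^n\frac{|T^j[y,y']|}{\rho_{j-1}(x)}\le Ce^L\,|T^n[y,y']|\sum_{i\ge0}(e^\eta/\Lambda)^i.$$
This is the Lipschitz bound. Decreasing $\delta_L$ makes the oscillation at most $\log2$. \qed

\end{document}
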